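\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\st}{\sqsubseteq}
\newcommand{\sm}{\smallsetminus}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\begin{document}
\title{Partial Steiner systems and an $\omega$-categorical\\ simple theory that is not low}
\author{Claude}
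\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple theory is low if, for each formula, the inconsistency of its instances along an indiscernible sequence is always witnessed by a bounded number of them. We construct a countable graph whose theory is $\omega$-categorical and simple, but not low. This answers a question of Casanovas. The graph is a reduct of a Fra\"{\i}ss\'e--Hrushovski limit of nested partial Steiner systems. With a single partial Steiner system, the same construction gives an $\omega$-categorical supersimple theory of finite rank without stable forking. Neither theory is CM-trivial.
\end{abstract}

\section{Introduction and preliminaries}

A formula $\varphi(x,y)$ is \emph{low} if there is $k<\omega$ such that, for every indiscernible sequence $(b_i\mid i<\omega)$, the set $\{\varphi(x,b_i)\mid i<\omega\}$ is either consistent or $k$-inconsistent. A simple theory is \emph{low} if every formula is low. All stable theories are low.

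The notion is due to Buechler \cite{Bu} and Shami \cite{Sh}, who proved that Lascar strong types and strong types agree in low theories. Simple theories that are not low were found in \cite{Ca} and \cite{CaKi}, but these are not $\omega$-categorical. Casanovas and Wagner \cite{CaWa} proved that $\omega$-categorical supersimple theories are low, and Palac\'{\i}n \cite{Pa} proved that $\omega$-categorical simple CM-trivial theories are low. Casanovas asked whether there is any $\omega$-categorical simple theory that is not low \cite[Problem~2]{Banff}. One difficulty is a shortage of examples: the earlier $\omega$-categorical simple theories known to us, including those obtained by Hrushovski's method, are all CM-trivial.

We show that there is such a theory. Our starting point is the study of generic incidence structures by Barbina and Casanovas \cite{BaCa} and by Conant and Kruckman \cite{CoKr}. There every finite configuration is allowed, and the resulting theories have $\mathrm{TP}_2$ and are not small. Here we amalgamate partial Steiner systems under a predimension bound. The blocks are arranged in trees, and the points carry a graph. An edge lowers the predimension, but each block through its two ends gives back part of the loss. A point on a chain of $m$ nested blocks is left with dimension $r_m$, while an edge inside the chain costs $\eta_m>0$, and $r_m/\eta_m$ tends to infinity. The edge relation therefore divides with unbounded dividing numbers. Deep blocks are algebraic only over large sets of points, which makes this compatible with $\omega$-categoricity.

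The predimension is not submodular. In Section~\ref{pre} we find a family of subsets on which it is, and in Section~\ref{clo} we derive a closure operator and a dimension. Section~\ref{amal} contains the amalgamation lemmas. In Section~\ref{limit} we build the limit and show that it is $\omega$-categorical, and in Section~\ref{simple} we prove that it is simple. Section~\ref{low} contains the two main results: a graph whose theory is $\omega$-categorical, simple and not low (Theorem~\ref{main}), and an $\omega$-categorical supersimple theory of finite rank without stable forking (Theorem~\ref{sf}).

The general scheme, in which a predimension bounds the size of a set and the independence theorem is checked on a triple amalgam, is Hrushovski's \cite{Hr}; see \cite{Ev,Wa} for published accounts. M\"uller and Tent \cite{MuTe} used a predimension with contributions from flags to build geometries of finite Morley rank that are not CM-trivial. Our removable elements adapt Hall's open configurations \cite{Ha}. A counterexample to the stable forking conjecture, based on vector spaces over an infinite division ring, was announced by Freitag and Mutchnik \cite{FrMu}. The point of Theorem~\ref{sf} is that the conjecture fails even for $\omega$-categorical theories of finite rank.

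We treat both examples at once. Fix $h\in\{1,\omega\}$. A \emph{level} is an integer $j$ with $1\le j\le h$.

\begin{defi}
A \textbf{system} consists of a set of \emph{points}, a set of \emph{blocks} of each level, an incidence relation between points and blocks, a graph $R$ on the points, and a function giving each block of level $j>1$ a \emph{parent} of level $j-1$. We require that a point on a block also lies on its parent. A \textbf{subsystem} is a subset closed under parents, with the induced structure.
\end{defi}

Systems are structures with one sort for the points and one for each level. The words \emph{child}, \emph{ancestor} and \emph{descendant} have their usual meaning. Two blocks are \emph{comparable} if they are equal or one is an ancestor of the other. A \emph{chain} is a set of pairwise comparable blocks that is closed under parents. Thus a chain of length $m\geq0$ has one block of each level up to $m$. A chain is \emph{full} if it has a block of every level, and a point \emph{lies on} a chain if it lies on all its blocks. A \emph{triangle} is an edge together with a block through both its ends.

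\begin{nota}
Put $r_j=4^{-j}$ for $j\ge0$. For each level $j$ put
\[u_j=r_{j-1}-r_j=3r_j,\qquad K_j=8j\,4^j,\qquad \eta_{j-1}=\frac1{32j\,16^j},\qquad q_j=\eta_{j-1}-\eta_j,\]
where $\eta_1=0$ if $h=1$. Then $q_j>0$ and
\begin{equation}\label{const}
K_ju_j=24j,\qquad K_jq_j\le K_j\eta_{j-1}=u_j/12 .
\end{equation}
For a block $e$ of level $j$ we write $u_e,K_e,q_e$ for $u_j,K_j,q_j$.
\end{nota}

Juxtaposition of sets sometimes denotes union. Simplicity will come from the following criterion.

\begin{fact}[{\cite[Theorem 4.2]{KiPi}}]\label{KP}
Suppose that a relation $a\ind_CB$ on the monster model of a complete theory is invariant and satisfies finite character, local character, extension, symmetry, transitivity (for $C\subseteq B\subseteq B'$, we have $a\ind_CB'$ if and only if $a\ind_CB$ and $a\ind_BB'$) and the independence theorem over models. Then the theory is simple and $\ind$ is nonforking independence.
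\end{fact}

\section{The predimension}\label{pre}

In this section we define the predimension and prove the two estimates on which everything else rests.

\begin{defi}
For a finite system $Y$, let
\[\delta(Y)=|\text{points}|+2\,|\text{blocks}|-\sum_{\text{incidences }(x,e)}u_e\;-\;\eta_0\,|\text{edges}|+\sum_{\text{triangles }(xx',e)}q_e .\]
The \textbf{cost} of an edge in $Y$ is $\eta_0-\sum q_e$, the sum being over the blocks of $Y$ through both ends.
\end{defi}

So $\delta(Y)$ has one \emph{term} for each element, incidence, edge and triangle. If the blocks through a point form a chain of length $m$, then the point and its incidences contribute $r_m$. If the blocks through both ends of an edge form a chain of length $m$, then its cost is $\eta_m$. Other edges may have negative cost.

\begin{defi}
An element $y$ of a finite system $Y$ is \textbf{removable} from $Y$ if either
\begin{itemize}
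\item $y$ is a point and the blocks of $Y$ through $y$ form a chain, or
\item $y$ is a block with no child in $Y$ and at most $K_y$ points in $Y$.
\end{itemize}
A subsystem $X$ of $D$ is \textbf{strong} in $D$, written $X\st D$, if for every finite subsystem $Y\not\subseteq X$ of $D$ some element of $Y\sm X$ is removable from $Y$.

A system $D$ is \textbf{tame} if $\emptyset\st D$, every finite subset of $D$ lies in a finite strong subsystem, and for each real $t$ the finite $Y\st D$ with $\delta(Y)\le t$ have bounded size.
\end{defi}

An element removable from $Y$ is removable from every subsystem of $Y$ containing it. A finite system $D$ is tame as soon as $\emptyset\st D$.

\begin{lemma}\label{strong}
\begin{enumerate}
\item The relation $\st$ is transitive, and int"ersections of strong subsystems are strong. If $X\st D$ and $D'$ is a subsystem of $D$, then $X\cap D'\st D'$. Strong subsystems of tame systems are tame.
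\item Let $X\st D$. A block $e\notin X$ has at most $K_e$ points in $X$, and the blocks of $X$ through a point $x\notin X$ form a chain.
\item If $X\st D$ with $D$ finite, then $D\sm X$ has an enumeration $y_1,\dots,y_n$ in which each $y_i$ is removable from the subsystem $X\cup\{y_1,\dots,y_i\}$.
\item If $D$ is tame, every finite subsystem $X$ lies in a smallest strong subsystem $X^*$. It is finite, and no element of $X^*\sm X$ is removable from $X^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts 1 and 3 follow directly from the definition. If part 2 fails, take for $Y$ the block $e$ with $K_e+1$ of its points in $X$, or the point $x$ with two incomparable blocks of $X$ through it, and add all ancestors. Then no element of $Y\sm X$ is removable from $Y$. For part 4, note that if $y$ is removable from $X^*$ then $X^*\sm\{y\}\st X^*$.
\end{proof}

\begin{remark}
If $\emptyset\st D$, then any $K_j+1$ points lie on at most one block of level $j$. Otherwise these points, two such blocks and their ancestors would form a subsystem with no removable element. So each level is a partial Steiner system.
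\end{remark}

Given subsystems $X$ and $Y$, we call an incidence or an edge \emph{crossing} if it joins $X\sm Y$ to $Y\sm X$. For a crossing edge $\gamma$, let $m(\gamma)$ be the greatest level of a block of $X\cup Y$ through both its ends, or $0$ if there is no such block.

\begin{lemma}\label{union}
Let $X,Y\st D$ be finite. Then
\[\delta(X)+\delta(Y)-\delta(X\cap Y)-\delta(X\cup Y)\ \ge\ \frac12\sum_{(x,e)\text{ crossing}}u_e\ +\sum_{\gamma\text{ crossing}}\eta_{m(\gamma)} .\]
\end{lemma}
\begin{proof}
Since $X\st X\cup Y$, we can list $Y\sm X$ as $y_1,\dots,y_n$ with $y_i$ removable from $U_i=X\cup\{y_1,\dots,y_i\}$. Let $V_i=U_i\cap Y$. The left hand side equals $-\sum_i\Delta_i$, where
\[\Delta_i=\big(\delta(U_i)-\delta(U_{i-1})\big)-\big(\delta(V_i)-\delta(V_{i-1})\big).\]
Thus $\Delta_i$ is the sum of the terms of $\delta(U_i)$ that involve both $y_i$ and an element of $X\sm Y$.

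Suppose that $y_i$ is a point. The blocks of $U_i$ through it form a chain, so a crossing edge $\gamma$ at $y_i$, together with its triangles in $U_i$, contributes at most $-\eta_{m(\gamma)}$. The remaining terms are the incidences $(y_i,e)$ with $e\in X\sm Y$, and the triangles $(y_ix,e)$ with $e\in X\sm Y$ and $x\in Y$. As $Y$ is strong, such a block $e$ has at most $K_e$ points in $Y$. So it contributes at most $-u_e+K_eq_e\le-u_e/2$.

Suppose that $y_i$ is a block $e$. It has at most $K_e$ points in $U_i$. Each point of $X\sm Y$ on $e$ therefore contributes at most $-u_e+K_eq_e\le-u_e/2$, counting its incidence with $e$ and its triangles in $e$. Summing over $i$ gives the result.
\end{proof}

A union of two strong subsystems need not be strong. The next lemma shows that making it strong does not increase the predimension.

\begin{lemma}\label{core}
Let $D$ be tame, and let $X$ be a finite subsystem such that each block $e\notin X$ has at most $2K_e$ points in $X$. Then $\delta(X^*)\le\delta(X)$.

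Suppose moreover that $Y\not\subseteq X$ is a finite subsystem whose blocks have level at most $j$, and that no element of $Y\sm X$ is removable from $Y$. Then $\delta(X^*)\le\delta(X)-u_j/6$.
\end{lemma}
\begin{proof}
Let $U=X^*$ and $Z=U\sm X$. No element of $Z$ is removable from $U$. Say that a block $e\in U$ through a point $x\in Z$ is \emph{lateral} at $x$ if it is incomparable with some block of $U$ through $x$. Call an incidence $(x,e)$ of $U$ \emph{spare} if either $x\in Z$ and $e$ is lateral at $x$, or $x\in X$ and $e\in Z$. Let $\sigma$ be the sum of $u_e$ over all spare incidences. We divide the terms of $\delta(U)-\delta(X)$ into three groups.

\emph{Points and incidences.} Let $x\in Z$ be a point, and let $i$ be the least level at which $U$ has two blocks through $x$. The lateral blocks at $x$ are exactly the blocks through $x$ of level at least $i$. Let $\lambda$ be the sum of $u_e$ over them, so that $\lambda\ge2u_i=6r_i$. Then $x$ and its incidences contribute $r_{i-1}-\lambda=4r_i-\lambda\le-\lambda/3$. The other new incidences are spare. Hence this group contributes at most $-\sigma/3$.

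\emph{Edges and triangles.} Since $\emptyset\st U$, we can order $U$ so that each element is removable from the initial segment that it ends. In particular, at most $K_e$ points of a block $e$ precede $e$.

Consider an edge $xx'$ with an end in $Z$, and choose such an end $x$. Let $T$ be the set of blocks of $U$ through both ends. The members of $T$ that precede the later of $x,x'$ form a chain; extend it to a maximal chain $T_0\subseteq T$. The edge and its triangles in blocks of $T_0$ contribute at most $0$. By maximality, each $e\in T\sm T_0$ is incomparable with a member of $T_0$, so $(x,e)$ is spare. Moreover $x'$ precedes $e$. We charge the triangle $(xx',e)$ to $(x,e)$, which receives at most $K_e$ charges in all.

The remaining new triangles have both points in $X$ and a block $e\in Z$. If $e$ has $n$ points in $X$, then $n\le2K_e$, so there are at most $nK_e$ such triangles. We share them equally among the corresponding $n$ spare incidences. By \eqref{const}, the whole group contributes at most $\sigma/12$.

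\emph{Blocks.} Let $e\in Z$ be a block of level $i$ with no child in $U$. It has more than $K_i$ points in $U$. All its incidences are spare, because a block through $x\in Z$ that is not lateral at $x$ has a child through $x$. These incidences account for at least $K_iu_i=24i$ in $\sigma$, while $e$ and its ancestors contribute at most $2i$. Every block of $Z$ is such a block or an ancestor of one. So this group contributes at most $\sigma/12$.

Altogether $\delta(U)\le\delta(X)-\sigma/6$.

Finally, let $Y$ be as in the statement. Then $Y\subseteq U$, since $U$ is strong. If $Y\sm X$ contains a point, some block of $Y$ is lateral at it. Otherwise $Y\sm X$ contains a block with no child in $Y$, and this block has a point in $X$. In both cases $\sigma\ge u_j$.
\end{proof}

\begin{cor}\label{submod}
If $D$ is tame and $X,Y\st D$ are finite, then
\[\delta\big((X\cup Y)^*\big)\ \le\ \delta(X\cup Y)\ \le\ \delta(X)+\delta(Y)-\delta(X\cap Y).\]
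\end{cor}
\begin{proof}
By Lemma~\ref{strong}(2), Lemma~\ref{core} applies to $X\cup Y$. The second inequality is Lemma~\ref{union}.
\end{proof}

\section{Closure and dimension}\label{clo}

Throughout this section $D$ is a tame system.

\begin{defi}
A strong subsystem $X$ of $D$ is \textbf{semiclosed} in $D$ if $\delta(Y)\ge\delta(Y\cap X)$ for every finite $Y\st D$. It is \textbf{closed} in $D$, written $X\le D$, if in addition the inequality is strict whenever $Y\not\subseteq X$.

For a finite subset $X$ of $D$, let $d(X)$ be the least value of $\delta(Y)$ with $Y$ finite and $X\subseteq Y\st D$.
\end{defi}

The least value exists, because tameness leaves only finitely many isomorphism types of $Y$ with $\delta(Y)$ below a given bound. If $X$ is finite and semiclosed, then $d(X)=\delta(X)$.

\begin{lemma}\label{closure}
\begin{enumerate}
\item The relations ``closed in'' and ``semiclosed in'' are transitive. If $X\le D$ and $D'\st D$, then $X\cap D'\le D'$. Intersections and directed unions of closed subsystems are closed.
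\item A finite $X\st D$ is closed if and only if $\delta(Y)>\delta(X)$ for all finite $Y\st D$ properly containing $X$.
\item Every subset $X$ lies in a smallest closed subsystem $\cl(X)$, which is the union of the closures of the finite subsets of $X$. If $X$ is finite, then so is $\cl(X)$, and $d(X)=\delta(\cl(X))$.
\item The function $d$ is monotone and submodular. For finite $X$, we have $y\in\cl(X)$ if and only if $d(X\cup\{y\})=d(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from the definitions and Lemma~\ref{strong}(1). Part 2 follows from Corollary~\ref{submod}, which gives $\delta(Y)-\delta(Y\cap X)\ge\delta((X\cup Y)^*)-\delta(X)$.

For part 3, let $X$ be finite. By tameness there is a maximal finite $Y$ with $X\subseteq Y\st D$ and $\delta(Y)=d(X)$. It is closed by part 2. If $X\subseteq X'\le D$, then $\delta(Y\cap X')\ge d(X)=\delta(Y)$, so $Y\subseteq X'$. Hence $Y=\cl(X)$. The infinite case follows from part 1.

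Submodularity of $d$ is Corollary~\ref{submod} applied to closures, and the rest of part 4 is now immediate.
\end{proof}

Closure and dimension are unchanged when computed inside a closed subsystem. For finite $X$ and arbitrary $Z$, put
\[d(X/Z)=\inf\{d(X\cup Z_0)-d(Z_0)\mid Z_0\subseteq Z\text{ finite}\}.\]
By Lemma~\ref{closure}, $d(X/Z)$ is nonnegative, does not increase as $Z$ grows, and equals $d(X/\cl(Z))$. We also have $d(XX'/Z)=d(X/X'Z)+d(X'/Z)$.

\section{Amalgamation lemmas}\label{amal}

An edge whose ends lie on a full chain costs nothing in the limit. Such edges will be allowed between independent sets, so our amalgams must allow them too.

\begin{defi}
Let $G=G_1\cup G_2$, where $G_1,G_2$ are subsystems, and let $X=G_1\cap G_2$. We say that $G$ is an \textbf{amalgam} of $G_1$ and $G_2$ over $X$ if there are no crossing incidences and, for each crossing edge, there is a full chain of $X$ on which both ends lie. The amalgam is \textbf{free} if there are no crossing edges.
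\end{defi}

For a finite subsystem $Y$ of an amalgam we have
\begin{equation}\label{add}
\delta(Y)=\delta(Y\cap G_1)+\delta(Y\cap G_2)-\delta(Y\cap X)-c(Y),
\end{equation}
where $c(Y)$ is the total cost in $Y$ of its crossing edges.

\begin{prop}\label{two}
Let $G$ be an amalgam of tame systems $G_1$ and $G_2$ over $X$, where $X$ is semiclosed in both. Then:
\begin{enumerate}
\item $G$ is tame, and $G_1$ and $G_2$ are semiclosed in $G$;
\item if $X\le G_2$, then $G_1\le G$;
\item $\delta(Y)-\delta(Y\cap G_1)\ge d(Y\cap G_2/X)$ for all finite $Y\st G$, where $d$ is computed in $G_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y\not\subseteq G_1$ be a finite subsystem of $G$. Some element of $(Y\cap G_2)\sm X$ is removable from $Y\cap G_2$. Its incidences and its children all lie in $G_2$, so it is removable from $Y$. Hence $G_1\st G$. Likewise $G_2\st G$, and by transitivity $\emptyset\st G$.

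Call a finite subsystem $Y$ \emph{good} if $Y_i=Y\cap G_i$ is strong in $G_i$ for $i=1,2$. Finite strong subsystems are good.

\medskip\noindent
\emph{Claim 1.} If $Y$ is good, there is a finite $X'\le X$ with $\delta(Y)-\delta(Y_1)\ge d(Y_2/X')$, where $d$ is computed in $G_2$.

\smallskip\noindent
\emph{Proof of Claim 1.} Let $x\in Y_2\sm X$ be an end of a crossing edge of $Y$. By Lemma~\ref{strong}(2), the blocks of $X$ through $x$ form a chain. This chain is full, and all crossing neighbours of $x$ lie on it. Let $m$ be the number of its blocks that belong to $Y$. Each crossing edge at $x$ has cost $\eta_m$ in $Y$.

If $m=h$, then $h=1$ and this cost is $0$. Otherwise, let $e(x)\in X\sm Y$ be the block of level $m+1$ in the chain. Since $Y_1\st G_1$, it has at most $K_{m+1}$ points in $Y_1$. So the crossing edges at $x$ cost at most $K_{m+1}\eta_m\le u_{e(x)}/2$ in total. It follows that $c(Y)\le\frac12\sum_xu_{e(x)}$.

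Let $X'$ be the closure in $X$ of $Y\cap X$ together with the blocks $e(x)$. Then $X'$ is semiclosed in $G_2$, and $X'\cap Y_2=Y\cap X$. The incidences $(x,e(x))$ are crossing for the pair $X',Y_2$. Corollary~\ref{submod} and Lemma~\ref{union} give
\[d(X'\cup Y_2)\le\delta(X'\cup Y_2)\le\delta(X')+\delta(Y_2)-\delta(Y\cap X)-c(Y).\]
Since $\delta(X')=d(X')$, the claim follows from \eqref{add}.

\medskip
By symmetry, $\delta(Y_i)\le\delta(Y)$ for $i=1,2$ whenever $Y$ is good. So good sets with bounded predimension have bounded size.

\medskip\noindent
\emph{Claim 2.} Every finite subset $F$ of $G$ lies in a good set.

\smallskip\noindent
\emph{Proof of Claim 2.} Choose a finite $W_0\st G_2$ containing $F\cap G_2$, and a finite $W_1\st G_1$ containing $F\cap G_1$ and $W_0\cap X$. For $n\ge1$ put $W_{n+1}=(W_{n-1}\cup(W_n\cap X))^*$, computed in $G_2$ if $n+1$ is even and in $G_1$ otherwise. The sets $W_n\cap X$ increase, and by Corollary~\ref{submod}
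\[\delta(W_{n+1})\le\delta(W_{n-1})+\delta(W_n\cap X)-\delta(W_{n-1}\cap X).\]
Hence the numbers $\Phi_n=\delta(W_n)+\delta(W_{n-1})-\delta(W_{n-1}\cap X)$ do not increase. As $X$ is semiclosed, $\delta(W_n)\le\Phi_n\le\Phi_1$. By tameness the $W_n$ have bounded size, so the increasing sequences $(W_{2n})$ and $(W_{2n+1})$ become constant. Their final values have the same intersection with $X$, and so their union is good.

\medskip\noindent
\emph{Claim 3.} Every good set $Y$ lies in a finite strong subsystem of $G$.

\smallskip\noindent
\emph{Proof of Claim 3.} For good $Y'\supseteq Y$, let $U(Y')$ be $Y^*$ computed in the finite tame system $Y'$. It is good, and it increases with $Y'$. A block $e\notin Y$ has at most $2K_e$ points in $Y$, so $\delta(U(Y'))\le\delta(Y)$ by Lemma~\ref{core}. Thus the sets $U(Y')$ have bounded size. Let $U(Y')$ be one of greatest size. It is strong in every good set containing $Y'$, and hence in $G$ by Claim 2.

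\medskip
The claims give parts 1 and 3. If $X\le G_2$ and $Y\not\subseteq G_1$, then the set $X'$ of Claim 1 is closed in $G_2$ and does not contain $Y_2$. So $d(Y_2/X')>0$, which gives part 2.
\end{proof}

\begin{defi}
Closed subsystems $A,B$ of a tame system $D$ are \textbf{independent over} $E$ if $A\cap B=E$, and $A\cup B$ is an amalgam of $A$ and $B$ over $E$ that is semiclosed in $D$.
\end{defi}

\begin{prop}\label{three}
Let $G_{12},G_{13},G_{23}$ be tame systems, where $G_{ij}=G_{ji}$. Suppose that, for $\{i,j,k\}=\{1,2,3\}$, the systems $G_{ij}$ and $G_{ik}$ meet in a common subsystem $A_i$, and that $A_i$ and $A_j$ are closed in $G_{ij}$ and independent over $E$ there. Let $G$ be the union of the three systems, with no further relations. Then $G$ is tame, each $G_{ij}$ is closed in $G$, and $A_1$ and $G_{23}$ are independent over $E$ in $G$.
\end{prop}
\begin{proof}
The subsystem $H=A_1\cup A_2\cup A_3$ is an amalgam of $A_i\cup A_j$ and $A_k$ over $E$, which is closed in both. By Proposition~\ref{two}, $H$ is tame and $A_i\cup A_j\le H$.

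We obtain $G$ from $H$ by adding the three systems $G_{ij}$ one at a time, in any order. Each step is a free amalgamation over $A_i\cup A_j$. This set is semiclosed in $G_{ij}$ and, by induction, in the part already built. So $G$ is tame and each stage is semiclosed in $G$. This applies in particular to $J=H\cup G_{23}=A_1\cup G_{23}$. Moreover $J$ is an amalgam of $A_1$ and $G_{23}$ over $E$, so $G_{23}\le J$.

By symmetry, it only remains to show that $G_{23}\le G$. Let $Y\st G$ be finite, with $Y\not\subseteq G_{23}$. Then
\[\delta(Y)\ge\delta(Y\cap J)\ge\delta(Y\cap G_{23}),\]
and the second inequality is strict unless $Y\cap A_1\subseteq E$. In that case \eqref{add} gives
\[\delta(Y)-\delta(Y\cap J)=\sum_{i=2,3}\big(\delta(Y\cap G_{1i})-\delta(Y\cap A_i)\big).\]
This is positive, because $A_i\le G_{1i}$ for both $i$ and $Y\cap G_{1i}\not\subseteq A_i$ for some $i$.
\end{proof}

\section{The Fra\"{\i}ss\'e limit}\label{limit}

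We now bound the size of a strong set uniformly in terms of its predimension.

For a finite system $Y$, let $\ell(Y)$ be the greatest level of a block of $Y$, or $0$ if there is none. For $j=0$ and for each level $j$, choose a positive integer $N_j$ such that $N_j\delta(Y)\in\mathbb{Z}$ whenever $\ell(Y)\le j$. Let
\[\Gamma=\bigcup_j\{t\mid t\ge j\text{ and }N_jt\in\mathbb{Z}\}.\]
This set has finitely many elements in each bounded interval, so we can list it as $0=t_0<t_1<\cdots$. It contains all natural numbers, so $t_i\le i$. If $\delta(Y)\ge\ell(Y)$, then $\delta(Y)\in\Gamma$.

\begin{defi}
Let $\K$ be the class of tame systems $D$ in which every finite $Y\st D$ satisfies
\[\delta(Y)\ge\ell(Y),\qquad\text{and}\qquad|Y|<4^i\ \text{ where }\ \delta(Y)=t_i.\]
\end{defi}

The empty set is closed in every member of $\K$. The class contains the strong subsystems of its members, and the union of any $\le$-chain of finite members.

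\begin{lemma}\label{control}
A tame system that is the union of at most three closed subsystems, each in $\K$, is in $\K$. In particular, if $X$ is closed in both $G_1\in\K$ and $G_2\in\K$, then every amalgam of $G_1$ and $G_2$ over $X$ is in $\K$, and $G_1$ and $G_2$ are closed in it.
\end{lemma}
\begin{proof}
Let $Y$ be finite and strong, and let $Y_k$ be its intersections with the given subsystems. We may assume that $Y\ne Y_k$ for all $k$. Then $\delta(Y)>\delta(Y_k)\ge\ell(Y_k)$ for all $k$, so $\delta(Y)\ge\ell(Y)$. If $\delta(Y)=t_i$, then $\delta(Y_k)\le t_{i-1}$ and $|Y|<3\cdot4^{i-1}$. The last statement follows from Proposition~\ref{two}.
\end{proof}

\begin{lemma}\label{edge}
Let $S$ consist of a chain $c$ of finite length $m\ge1$ and two adjacent points $x,y$ on $c$. Then $S\in\K$ and $c\le c\cup\{x\}\le S$.
\end{lemma}
\begin{proof}
Every subsystem of $S$ is strong. A subsystem $Y$ with $j$ blocks has predimension $2j$, $2j+r_j$ or $2j+2r_j-\eta_j$, according as it has no point, one point or two points. Since $\eta_j<r_j$, these values increase, which gives the two closed inclusions. If $Y\neq\emptyset$ and $\delta(Y)=t_i$, then $i\ge\delta(Y)\ge\max(1,2j)$, so $|Y|\le j+2<4^i$.
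\end{proof}

By Lemma~\ref{control}, the finite members of $\K$ have the amalgamation property for closed embeddings, and they fall into countably many isomorphism types. The usual Fra\"{\i}ss\'e argument gives a countable $M\in\K$ with the following properties:
\begin{itemize}
\item every finite member of $\K$ is isomorphic to a closed subsystem of $M$;
\item every isomorphism between finite closed subsystems of $M$ extends to an automorphism.
\end{itemize}
Let $T_h$ be the theory of $M$, and let $\M$ be its monster model.

\begin{prop}\label{cat}
The theory $T_h$ is $\omega$-categorical, and $\M\in\K$. Moreover:
\begin{enumerate}
\item isomorphisms between small closed subsystems of $\M$ are elementary;
\item if $D\in\K$ is small and $X$ is closed in both $D$ and $\M$, then $D$ embeds over $X$ as a closed subsystem of $\M$;
\item elementary submodels of $\M$ are closed.
\end{enumerate}
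\end{prop}
\begin{proof}
By Lemma~\ref{core}, a point has dimension at most $1$ and a block of level $j$ has dimension at most $2j$. So the tuples in a fixed finite product of sorts have bounded dimension, and their closures have bounded size. Hence $\mathrm{Aut}(M)$ has finitely many orbits on that product. Therefore $T_h$ is $\omega$-categorical and $M$ is saturated.

Whether a finite set is strong depends only on its type. Since $M$ is saturated, the same is then true of being closed. Every finite tuple of $\M$ has the type of a tuple of $M$. So $\M\in\K$, and the type of a finite closed subsystem is determined by its isomorphism type. Part 1 follows.

For part 2, give each finite closed subsystem of $D$ the type of its closed copies in $M$. These types are coherent, so by compactness $D$ has a closed copy in $\M$. By part 1 we can move this copy so that the embedding fixes $X$. Part 3 holds because the closure of a finite tuple is finite and invariant over the tuple.
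\end{proof}

\section{Simplicity}\label{simple}

In this section all sets are small subsets of $\M$. We write $X\ind_CZ$ if $\cl(XC)$ and $\cl(ZC)$ are independent over $\cl(C)$. We first express this relation in terms of dimension.

\begin{prop}\label{dim}
We have $X\ind_CZ$ if and only if $\cl(XC)\cap\cl(ZC)=\cl(C)$ and $d(X_0/ZC)=d(X_0/C)$ for all finite $X_0\subseteq X$.
\end{prop}
\begin{proof}
Let $A=\cl(XC)$, $B=\cl(ZC)$ and $E=\cl(C)$. We may assume that $A\cap B=E$. If $A_0\subseteq\cl(X_0E)$ is finite, then $d(X_0/W)=d(A_0/W)+d(X_0/A_0W)$ for $W=E$ and for $W=B$. Neither summand increases when $E$ is replaced by $B$. So the condition on dimensions is equivalent to
\begin{equation}\label{dind}
d(A_0/B)=d(A_0/E)\quad\text{for all finite }A_0\subseteq A.
\end{equation}

Suppose that $A$ and $B$ are independent over $E$. Let $A_0\subseteq A$ and $B_0\subseteq B$ be finite, and let $Y=\cl(A_0B_0)$. By semiclosedness and Proposition~\ref{two}(3),
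\[d(A_0B_0)=\delta(Y)\ge\delta(Y\cap(A\cup B))\ge\delta(Y\cap B)+d(Y\cap A/E)\ge d(B_0)+d(A_0/E).\]
This gives \eqref{dind}.

Conversely, assume \eqref{dind}. Let $A_0\subseteq A$ and $B_0\subseteq B$ be finite, and let $\varepsilon>0$. Choose a finite $E_0\subseteq E$ with $d(A_0/E_0)<d(A_0/E)+\varepsilon$. Put
\[A_1=\cl(A_0E_0),\qquad E_1=A_1\cap E,\qquad B_1=\cl(B_0E_1),\qquad W=A_1\cup B_1.\]
Then $A_1\cap B_1=E_1$ and
\[\delta(A_1)-\delta(E_1)=d(A_0/E_1)<d(A_0/B_1)+\varepsilon=d(W)-\delta(B_1)+\varepsilon.\]
Together with Corollary~\ref{submod}, this gives
\begin{equation}\label{squeeze}
d(W)\le\delta(W^*)\le\delta(W)\le\delta(A_1)+\delta(B_1)-\delta(E_1)<d(W)+\varepsilon.
\end{equation}
We use \eqref{squeeze} three times. Each time, $A_0$ and $B_0$ are chosen to contain a given finite configuration, and $\varepsilon$ is arbitrarily small.

First, an incidence $(x,e)$ between $A\sm E$ and $B\sm E$ would give $u_e/2<\varepsilon$ by Lemma~\ref{union}. So there is none. Given an edge between $A\sm E$ and $B\sm E$, the blocks of $A\cup B$ through both ends therefore lie in $E$, and they form a chain by Lemma~\ref{strong}(2). If this chain had length $m<h$, then Lemma~\ref{union} would give $0<\eta_m<\varepsilon$. So it is full, and $A\cup B$ is an amalgam.

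Second, suppose that a finite subsystem $Y$ witnesses that $A\cup B$ is not strong, and let $j=\ell(Y)$. Note that $j\ge1$. Take $A_0=Y\cap A$ and $B_0=Y\cap B$. Lemma~\ref{core} gives $u_j/6\le\delta(W)-\delta(W^*)<\varepsilon$, a contradiction. So $A\cup B\st\M$.

Third, let $Y\st\M$ be finite, and again take $A_0=Y\cap A$ and $B_0=Y\cap B$. Then $W^*\subseteq A\cup B$, and so $Y\cap W^*=Y\cap(A\cup B)$. By Corollary~\ref{submod},
\[\delta(Y)-\delta(Y\cap(A\cup B))\ge\delta((W^*\cup Y)^*)-\delta(W^*)\ge d(W)-\delta(W^*)>-\varepsilon.\]
Hence $A\cup B$ is semiclosed.
\end{proof}

\begin{theorem}\label{issimple}
The theory $T_h$ is simple, and $\ind$ is nonforking independence.
\end{theorem}
\begin{proof}
We check the conditions of Fact~\ref{KP}. Invariance and symmetry are clear from the definition, and finite character follows from Proposition~\ref{dim}.

\emph{Local character.} Let $a$ be finite and $B$ arbitrary. Choose a countable $C_0\subseteq B$ with $d(a/C_0)=d(a/B)$. Then choose countable sets $C_n\subseteq C_{n+1}\subseteq B$ with $\cl(aC_n)\cap\cl(B)\subseteq\cl(C_{n+1})$. For $C=\bigcup_nC_n$ we have $a\ind_CB$. Here and below, the equality of dimensions for $a$ implies it for the subtuples of $a$, by the first paragraph of the proof of Proposition~\ref{dim}.

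\emph{Extension.} Let $C\subseteq B$. The free amalgam of a copy of $\cl(aC)$ and $\cl(B)$ over $\cl(C)$ is in $\K$ by Lemma~\ref{control}. Embed it over $\cl(B)$ as a closed subsystem of $\M$. The copy $a'$ of $a$ satisfies $a'\equiv_Ca$ and $a'\ind_CB$.

\emph{Transitivity.} Let $E\subseteq E'\subseteq B$ be closed, and let $A=\cl(aE)$. By Proposition~\ref{dim}, the only point that is not immediate is that $a\ind_EB$ implies $\cl(A\cup E')\cap B=E'$.

Now $A\cup E'$ is an amalgam of $A$ and $E'$ over $E$, so it is tame and $E'$ is closed in it. Also $A\cup B$ is an amalgam of $A\cup E'$ and $B$ over $E'$. Hence $A\cup E'\le A\cup B$ by Proposition~\ref{two}. Let $Y=\cl(Y_0)$, where $Y_0\subseteq A\cup E'$ is finite. Then
\[\delta(Y)\ge\delta(Y\cap(A\cup B))\ge\delta(Y\cap(A\cup E'))\ge d(Y_0)=\delta(Y).\]
So equality holds throughout, and $Y\cap B\subseteq(A\cup E')\cap B=E'$.

\emph{Independence theorem.} Let $E$ be a model, and let $A_2,A_3\supseteq E$ be closed with $A_2\ind_EA_3$. Let $a_2\equiv_Ea_3$, with $a_i\ind_EA_i$ for $i=2,3$. Put $G_{23}=\cl(A_2A_3)$. For $i=2,3$, take a copy $G_{1i}$ of $\cl(a_iA_i)$ over $A_i$. We arrange that the copies of $\cl(a_2E)$ and $\cl(a_3E)$ are one system $A_1$, with $a_2$ and $a_3$ corresponding to the same tuple $a$, and that there are no other identifications.

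By Proposition~\ref{three} and Lemma~\ref{control}, the union $G$ is in $\K$ and each $G_{ij}$ is closed in it. Embed $G$ over $G_{23}$ as a closed subsystem of $\M$. Then $a\equiv_{A_i}a_i$ for $i=2,3$ by Proposition~\ref{cat}, and $a\ind_EA_2A_3$ by Proposition~\ref{three}.
\end{proof}

\section{Lowness and stable forking}\label{low}

We first take $h=\omega$.

\begin{theorem}\label{main}
There is a countable graph whose theory is $\omega$-categorical and simple, but not low. The edge relation itself is not low.
\end{theorem}
\begin{proof}
Consider the graph $R$ on the points of $M$. It is definable in $M$, so its theory is $\omega$-categorical and simple by Proposition~\ref{cat} and Theorem~\ref{issimple}. A sequence of points that is indiscernible in $\M$ is indiscernible in the graph. It is therefore enough to show that $R(x,y)$ is not low in $T_\omega$.

Fix $m\ge1$ and a chain $c$ of length $m$. Let $I$ consist of $c$ and points $b_1,b_2,\dots$ on $c$, with no edges. It is built by successive free amalgamations over $c$. By Lemmas~\ref{edge} and~\ref{control}, $I\in\K$ and each $X_k=c\cup\{b_1,\dots,b_k\}$ is closed in $I$. Embed $I$ as a closed subsystem of $\M$. Every permutation of the $b_i$ is an automorphism of $I$, so $(b_i\mid i\ge1)$ is indiscernible.

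Suppose that $k<r_m/\eta_m$. Let $\Sigma$ be the system obtained from $X_k$ by adding a point $x$ on $c$ that is adjacent to $b_1,\dots,b_k$. It is the free amalgam over $c\cup\{x\}$ of $k$ copies of the system of Lemma~\ref{edge}, so $\Sigma\in\K$. The point $x$ is removable from $\Sigma$, and
\[\delta(\Sigma)-\delta(X_k)=r_m-k\eta_m>0.\]
So $X_k\le\Sigma$, and $\Sigma$ embeds in $\M$ over $X_k$. Thus $\{R(x,b_i)\mid i\le k\}$ is consistent.

Suppose now that $k>1/\eta_m$, and that some $x\in\M$ is adjacent to $b_1,\dots,b_k$. Then $x\notin X_k$. The blocks of $c$ through $x$ form a chain of some length $j\le m$, so
\[\delta(X_k\cup\{x\})-\delta(X_k)=r_j-k\eta_j\le1-k\eta_m<0.\]
A block $e\notin X_k$ has at most $K_e+1$ points in $X_k\cup\{x\}$. So Lemma~\ref{core} gives $\delta((X_k\cup\{x\})^*)<\delta(X_k)$, which contradicts $X_k\le\M$.

Hence $\{R(x,b_i)\mid i\ge1\}$ is inconsistent, but it is not $k$-inconsistent for any $k<r_m/\eta_m$. Since $r_m/\eta_m=512(m+1)4^m$ is unbounded, $R(x,y)$ is not low.
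\end{proof}

A simple theory has \emph{stable forking} if, whenever a complete type over a model forks over a subset $C$, it contains an instance of a stable formula that forks over $C$ (see \cite{KiPi2}). We now take $h=1$, so that the language is finite and an edge inside a block costs nothing.

\begin{theorem}\label{sf}
The theory $T_1$ is $\omega$-categorical and supersimple of finite SU-rank, and it does not have stable forking.
\end{theorem}
\begin{proof}
All dimensions lie in $\frac1{512}\mathbb{Z}$, so the infimum defining $d(a/B)$ is attained. Let $C\subseteq B$ and suppose that $d(a/B)=d(a/C)$. If $y\in\cl(aC)\cap\cl(B)$, then
\[d(a/C)=d(y/C)+d(a/Cy)\ge d(y/C)+d(a/B).\]
So $d(y/C)=0$, and hence $y\in\cl(C)$. By Proposition~\ref{dim}, $a\ind_CB$. Thus forking always lowers the dimension, and $\mathrm{SU}(a/C)\le512\,d(a/C)$.

Given $n$, let $S_n$ consist of one block $e$ and points $a_i,b_j$ on $e$, for $i,j<n$, with an edge $a_ib_j$ exactly when $i<j$ and no other edges. Since $\{e\}$ is a full chain, $S_n$ is built by successive amalgamations over $\{e\}$. So $S_n\in\K$.

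Every pair $X$ of points is closed in $S_n$. Indeed $X$ is strong and $\delta(X)\le2$. Let $Y\supsetneq X$ be strong, with $p$ points. If $e\in Y$, then $\delta(Y)=2+p/4>2$. Otherwise $p\le K_1=32$, and $\delta(Y)-\delta(X)\ge(p-2)(1-32\eta_0)>0$. It follows that single points are closed in $S_n$ as well.

Let $b\in\M$ be a point with $\{b\}$ closed, and let $N$ be a model containing $b$. By Lemma~\ref{control} and Proposition~\ref{cat}, there are points $a,a'\notin N$ such that $N\cup\{a\}$ and $N\cup\{a'\}$ are closed, the only relation between $a$ and $N$ is the edge $ab$, and $a'$ has no relation with $N$. Then $\tp(a'/N)$ does not fork over $\emptyset$. The type $\tp(a/N)$ does fork over $\emptyset$, because $d(a/b)=1-\eta_0<d(a)$.

Let $\psi(x,\bar m)\in\tp(a/N)$ be any formula that forks over $\emptyset$. Then $\models\neg\psi(a',\bar m)$. Let $C=\cl(b\bar m)$. By Proposition~\ref{two}, $C\cup\{a\}$ and $C\cup\{a'\}$ are closed. For each $j<n$, amalgamate freely with $S_n$ a copy $C_j$ of $C$ over $\{b_j\}$, with $b_j$ corresponding to $b$. The result $S'$ is in $\K$. Since $\{a_i,b_j\}\le S_n$, we have
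\[C_j\cup\{a_i\}\ \le\ C_j\cup S_n\ \le\ S'.\]
Embed $S'$ as a closed subsystem of $\M$, and let $\bar m_j\in C_j$ be the copy of $\bar m$. Then $a_i\bar m_j\equiv a\bar m$ if $i<j$, and $a_i\bar m_j\equiv a'\bar m$ otherwise. So $\psi(a_i,\bar m_j)$ holds exactly when $i<j$. As $n$ is arbitrary, $\psi$ is unstable.
\end{proof}

\begin{cor}
Neither $T_1$ nor the theory of the graph in Theorem~\ref{main} is CM-trivial.
\end{cor}
\begin{proof}
Countable $\omega$-categorical simple CM-trivial theories are low \cite{Pa}, which settles the case of the graph. In a supersimple CM-trivial theory the independence relation is stable \cite{PaWa}. But in a closed copy of $S_n$ we have $a_i\ind b_j$ if and only if $i\ge j$.
\end{proof}

\end{document}
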